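\documentclass{amsart}
\usepackage{amsmath,amsfonts}
\usepackage{latexsym}
\title[Lower bounds for the loss under condition $(\Psi)$]{Solvability under condition $(\Psi)$: lower bounds for the loss of derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{df}{Definition}
\newcommand{\re}{{\mathbb R}}
\newcommand{\rn}{{\mathbb R}^{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cqd}{\hfill$\Box$\medskip}
\newcommand{\pf}{{\em Proof}: }
\begin{document}

\begin{abstract}
Given a pseudodifferential operator $P$ of principal type satisfying the
Nirenberg--Treves condition $(\Psi)$, the equation $Pu=f$ can be solved locally
with a loss of $3/2$ derivatives, but in general not with a loss of one. We
prove that the loss of one derivative cannot be rescued by a logarithm, or by any
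other factor that grows more slowly than all powers of the frequency. For each
such factor, and in each dimension $n\geq3$, we construct a smooth principal symbol
satisfying $(\Psi)$ for which the loss is greater, whatever the lower-order
terms. We also construct, for each $k\geq1$, a principal symbol of class $C^k$ for which
the loss is at least $1+1/(2k+2)$. Solvability with a loss of $1+\ep$
derivatives for all $\ep>0$ is therefore false at every finite level of smoothness.
Whether it is true for smooth symbols is not decided here.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq3$. We write the points of $\rn$ as $(t,x,y)$, with $t,x\in\re$ and
$y\in\re^{n-2}$, and the dual variables as $\zeta=(\tau,\xi,\eta)$. We put
$D=-i\partial$, $\la\zeta\ra=(1+|\zeta|^2)^{1/2}$ and $\Lambda=\la D\ra$.
The $L^2$-norm is denoted $||\cdot||$, and $||u||_s=||\Lambda^su||$ is the norm
of the Sobolev space $H^s$. By a {\em weight} we mean a nondecreasing function
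$\omega:[1,\infty)\to[1,\infty)$ such that $\omega(\lambda)=O(\lambda)$. A weight is
{\em subpolynomial} if $\omega(\lambda)=O(\lambda^\ep)$ for every $\ep>0$. To each weight
corresponds the space
\[
H^s_\omega\,=\,\{\,\omega(\Lambda)u;\ u\in H^s\,\},
\]
which lies between $H^s$ and $H^{s-1}$.

\begin{df}
A first-order operator $P$ is {\em $H^s$-solvable with excess $\omega$} if, for
each compactly supported $f\in H^s$, there is a $u\in H^s_\omega$ such that $Pu=f$ in
some neighborhood of the origin.
\end{df}

Excess $\omega\equiv1$ corresponds to a loss of one derivative with respect to
the elliptic case, and excess $\lambda^\mu$ to a loss of $1+\mu$ derivatives.

Suppose that the principal symbol $p$ of $P$ has real part $\tau$. Then $P$ is of
principal type, and condition $(\Psi)$ of Nirenberg and Treves \cite{NT} says
that, on $\tau=0$, the function $\im p$ never passes from negative to positive
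values as $t$ increases. (For the equivalence with the invariant definition, see
\cite[Theorem 26.4.12]{H4}.) For classical operators satisfying $(\Psi)$,
the excess $\lambda^{1/2}$ always suffices \cite{L06}, and the excess $1$ does
not \cite{L94}. It is an open problem to determine which weights in between suffice.
We answer this for all subpolynomial weights, and show that
small powers also fail if the symbol has only finitely many derivatives.

Let us describe the operators. Fix $\gamma>0$, let $a(t)=\exp(-|t|^{-\gamma})$, $a(0)=0$, and
let $a_+$ be equal to $a$ for $t\geq0$ and to zero for $t\leq0$. Both functions
are smooth, with bounded derivatives. Given a function $c(x,y)\geq0$, we consider
\begin{equation}\label{P}
P\,=\,D_t-i\,a(t)D_x-i\,a_+(t)\,c(x,y)\,\Lambda+R,
\end{equation}
where $R$ is any classical pseudodifferential operator of order zero whose symbol
estimates are uniform on $\rn$. The principal symbol of $P$ has real part $\tau$, and
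\[
\im p\,=\,-a(t)\,\big(\xi+{\mathbf 1}_{t>0}\,c(x,y)|\zeta|\big).
\]
Since $a\geq0$ and the last factor is nondecreasing in $t$, every operator
of the form \eqref{P} satisfies $(\Psi)$.

\begin{thm}\label{t}
In each of the following cases there exists $c\geq0$, with the stated regularity,
such that for no $R$ and no $s\in\re$ is the operator \eqref{P} $H^s$-solvable with the
stated excess.
\begin{enumerate}
\item[(i)] A subpolynomial weight $\omega$ is given. The function $c$ is smooth, with
all derivatives bounded, and the excess is $\omega$.
\item[(ii)] An integer $k\geq1$ is given. The function $c$ is of class $C^k$, and the
excess is $\lambda^\mu$, for any $0\leq\mu<1/(2k+2)$.
\item[(iii)] A number $\sigma>1$ is given. The function $c$ is in the Gevrey class
$G^\sigma$, and the excess is $(1+\log\lambda)^\mu$, for any $0\leq\mu<(\sigma-1)/2$.
\end{enumerate}
\end{thm}

In (ii), $c$ is smooth in the half-space $y_1>0$, so that $Pu$ is defined
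there for every $u\in H^s_\omega$. We prove that the equation cannot be solved even in the part of a
neighborhood of the origin lying in that half-space. In (iii), the choice
$\gamma=1/(\sigma-1)$ puts $a$ and $a_+$ in $G^\sigma$ as well. Part (i) can be restated as a
necessary condition on the weight:

\begin{cor}\label{c}
Let $n\geq3$ and $s\in\re$. If all classical first-order operators of principal type on
$\rn$ satisfying $(\Psi)$ are $H^s$-solvable with excess $\omega$, then
\[
\limsup_{\lambda\to\infty}\frac{\log\omega(\lambda)}{\log\lambda}\,>\,0.
\]
\end{cor}

The necessity of $(\Psi)$ for local solvability is due to Moyer and H\"ormander
\cite[Section 26.4]{H4}. Its sufficiency with a loss of one derivative was proven by
Beals and Fefferman \cite{BF} for differential operators, and by Lerner \cite{L88}
in two dimensions. Hence $n\geq3$ is needed in Corollary~\ref{c}.
Dencker \cite{D} proved sufficiency in general, with a loss of two
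derivatives, and Lerner \cite{L06} brought the loss down to $3/2$.

The results closest to ours are Lerner's counterexample \cite{L94} to solvability
with excess $1$, and its simplification by H\"ormander \cite{H96}; see also
\cite[Chapter 3]{Lb}. Our general scheme is theirs. It exploits the fact that $D_x\leq D_x+V(x)$
does not imply the same inequality for the positive spectral projections of these
two operators, and it assembles a sequence of such pairs into one symbol. What we
add is a choice of $V$ for which this failure of monotonicity is complete up to a
{\em power} of the scale on which $V$ varies. That choice is made in Section~\ref{s2}. It uses
products of fractional powers, a device familiar from the theory of Toeplitz
operators with discontinuous symbols \cite[Chapter 5]{BS}. In Section~\ref{s3} we
construct $c$, and in Section~\ref{s4} we prove Theorem~\ref{t} and draw a
consequence for a priori estimates.

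We do not determine the optimal exponent for smooth symbols. Theorem~\ref{t} is
compatible with solvability with a loss of $1+\ep$ derivatives for every $\ep>0$. It shows
that such a statement could not be improved to any fixed subpolynomial excess, and that it would
require infinitely many derivatives of the symbol.

\section{A Model in the Plane}\label{s2}

Given a smooth function $V$ on $\re$, let
\begin{equation}\label{L}
L_V\,=\,\partial_t-a(t)D_x-a_+(t)V(x).
\end{equation}
For $t<0$, functions holomorphic in the upper half-plane produce solutions of $L_VU=0$
which decay away from $t=0$. For $t>0$, so do their conjugates, multiplied by $e^{-i\varphi}$, where
$\varphi'=V$. We shall choose an increasing $\varphi$ for which two such solutions
nearly match at $t=0$.

Fix $0<\ep<1/6$ and an integer $m\geq\ep^{-2}$. For $0<w<1$, let $d=w^\ep$, so that
$w<d<1$. In this section, the positive constants $C,C_l,C_\alpha$ never depend on $w$. Using the
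principal branch of the power, define
\begin{equation}\label{u}
u(z)\,=\,\prod_{\nu=1}^m\Big(\frac{z-\nu d+iw}{d}\Big)^{-\ep},\qquad \im z>-w.
\end{equation}
For real $x$, let $\theta_\nu(x)=\arg(x-\nu d+iw)\in(0,\pi)$ and
$\theta=\theta_1+\cdots+\theta_m$. We then put
\begin{equation}\label{V}
\varphi=-2(1-\ep)\theta\quad\mbox{and}\quad
V(x)=\varphi'(x)=2(1-\ep)\sum_{\nu=1}^m\frac{w}{(x-\nu d)^2+w^2}\,>\,0.
\end{equation}
Each term of this sum equals $-\im\,(x-\nu d+iw)^{-1}$. Therefore
\begin{equation}\label{dV}
|V^{(l)}(x)|\,\leq\,2m\,l!\,w^{-1-l},\ \ \mbox{for all}\ l\geq0.
\end{equation}

\begin{lem}\label{lu}
The function $u$ has the following properties.
\begin{enumerate}
\item[(a)] $|u^{(l)}(z)|\leq C_l\,w^{-\ep-l}$ for $\im z\geq0$ and $l\geq0$.
\item[(b)] $|u(z)|\geq1/C$ if the real and imaginary parts of $z$ belong to $[0,d]$.
\item[(c)] Given $\rho>0$, for small $w$ we have $|u(z)|\leq Cw$ whenever $\im z\geq0$ and $|z|\geq\rho$.
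\item[(d)] The function $q=u-e^{-i\varphi}\bar u$, defined on the real line,
satisfies $||q||\leq Cw^{1/2-\ep}$.
\end{enumerate}
\end{lem}

\pf
Let $\im z\geq0$. All the numbers $|z-\nu d+iw|$ are at least $w$, and at most one of
them is less than $d/2$. Hence $|u(z)|\leq2^{m\ep}(d/w)^\ep\leq Cw^{-\ep}$. Each
differentiation of a factor of \eqref{u} multiplies it by a constant times
$(z-\nu d+iw)^{-1}$, and (a) follows from Leibniz' rule.

Under the hypothesis of (b), we have $|z-\nu d+iw|\leq(m+2)d$ for all $\nu$, which
proves (b). Under that of (c), we have $|z-\nu d+iw|\geq|z|-md\geq\rho/2$ for small $w$. Then
$|u(z)|\leq(2d/\rho)^{m\ep}\leq Cw$, because $m\ep^2\geq1$.

On the real line, $u=|u|e^{-i\ep\theta}$, so $\bar u=e^{2i\ep\theta}u$ and
\[
q\,=\,u-e^{2i(1-\ep)\theta}e^{2i\ep\theta}u\,=\,(1-e^{2i\theta})\,u.
\]
Moreover,
\[
|1-e^{2i\theta(x)}|\,\leq\,\sum_{\nu=1}^m|1-e^{2i\theta_\nu(x)}|\,=\,
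\sum_{\nu=1}^m\frac{2w}{|x-\nu d+iw|}.
\]
Each term on the right has $L^2$-norm $2\sqrt{\pi w}$. Together with (a), this gives (d).
\cqd

Thus $\varphi$ increases by almost $2\pi$ near each point $\nu d$. Away from
these points, $e^{i\varphi}$ does not distinguish that from a small decrease.

From now on, $\chi\in C_c^\infty(-1,1)$ is a fixed function, with $0\leq\chi\leq1$, equal
to $1$ on $[-1/2,1/2]$.

\begin{lem}\label{lv}
Let $0<r<1$. For all sufficiently small $w$, there exists
$v\in C_c^\infty((-r,r)^2)$ such that
\begin{equation}\label{v}
||v||=1,\qquad||L_Vv||\leq w^{1/2-3\ep}\qquad\mbox{and}\qquad
|\partial^\alpha v|\leq C_\alpha\,w^{-2\ep-|\alpha|}\ \ \mbox{for all}\ \alpha.
\end{equation}
\end{lem}

\pf
Let $A(t)=\int_0^ta$ and $S=|A|$. The function $S$ is smooth, vanishes to infinite order at
$0$, and satisfies $S(t)\leq|t|$. Define
\[
U(t,x)\,=\,\left\{
\begin{array}{ll}
u(x+iS(t)),&\ \mbox{if}\ t\leq0,\\[1mm]
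e^{-i\varphi(x)}\,\overline{u(x+iS(t))}+\chi(t/d)\,q(x),&\ \mbox{if}\ t\geq0.
\end{array}\right.
\]
At $t=0$, both expressions equal $u(x)$, and all their derivatives involving
$\partial_t$ vanish. Hence $U$ is smooth. By \eqref{dV} and Lemma~\ref{lu}(a), we have
\begin{equation}\label{dU}
|\partial^\alpha U|\,\leq\,C_\alpha\,w^{-\ep-|\alpha|}\ \ \mbox{for}\ |t|\leq1.
\end{equation}

For $t\leq0$, we have $S'=-a$, so $\partial_tU=aD_xU$ and $L_VU=0$. For $t\geq0$, we have
$S'=a$, so $\overline{u(x+iS(t))}$ is annihilated by $\partial_t-aD_x$. Since
$(D_x+V)e^{-i\varphi}=e^{-i\varphi}D_x$ as operators, we get
\begin{equation}\label{LU}
L_VU\,=\,d^{-1}\chi'(t/d)\,q\,-\,a(t)\chi(t/d)\,(D_x+V)q,\qquad t\geq0.
\end{equation}
By Lemma~\ref{lu}(d), the first term has $L^2$-norm at most $Cd^{-1/2}w^{1/2-\ep}$.
Since $a$ is flat at $0$, we have $a(t)\leq Cw^3$ for $|t|\leq d=w^\ep$. As
$|(D_x+V)q|\leq Cw^{-2}$, the second term is bounded pointwise by $Cw$.

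Now let $\tilde v=\chi(t/r)\chi(x/r)U$, and suppose that $d<r/2$. The terms of $L_V\tilde v$ in
which the cutoff is differentiated are bounded by $C|U|$. They are supported in the part of
$[-r,r]^2$ where $|t|\geq r/2$ or $|x|\geq r/2$. There,
$|x+iS(t)|\geq\min\{r/2,S(r/2)\}$, and $\chi(t/d)$ vanishes unless $|x|\geq r/2$. Since
$|q|\leq2|u|$, Lemma~\ref{lu}(c) gives $|U|\leq Cw$ on that set. With \eqref{LU}, we obtain
\[
||L_V\tilde v||\,\leq\,Cd^{-1/2}w^{1/2-\ep}+Cw\,\leq\,Cw^{1/2-3\ep/2}.
\]
On the square $[-d,0]\times[0,d]$ we have $|\tilde v|\geq1/C$, by Lemma~\ref{lu}(b). Hence
$||\tilde v||\geq w^\ep/C$. The function $v=\tilde v/||\tilde v||$ then satisfies
$||L_Vv||\leq Cw^{1/2-5\ep/2}$, which is at most $w^{1/2-3\ep}$ for small $w$. The bounds
on its derivatives follow from \eqref{dU}.
\cqd

\section{Construction of the Symbol}\label{s3}

We shall place a sequence of models over disjoint intervals of the $y_1$-axis. For $j\geq1$, let
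\[
\chi_j(y)\,=\,\chi\big(2^{j+2}(y_1-2^{-j})\big).
\]
These functions have disjoint supports, contained in $y_1>0$. Choose
$g_j\in C_c^\infty(\re^{n-2})$, with $||g_j||=1$, supported in the ball of center
$(2^{-j},0,\dots,0)$ and radius $2^{-j-3}$. Then $\chi_j=1$ on the support of $g_j$. In case
(iii) of Theorem~\ref{t}, we take $\chi$ in a Gevrey class $G^{\sigma'}$ with $1<\sigma'<\sigma$.

Put $\ep_j=1/(j+6)$. For a small $w_j$ to be chosen, let $V_j$ and $v_j$ be given by
\eqref{V} and Lemma~\ref{lv}, with $\ep=r=\ep_j$ and $w=w_j$. According to the case, define
\begin{equation}\label{lambda}
\mbox{(i)}\ \lambda_j=w_j^{-j-2},\qquad
\mbox{(ii)}\ \lambda_j=w_j^{-k-1-\ep_j},\qquad
\mbox{(iii)}\ \lambda_j=\exp\big(\sigma w_j^{-1/(\sigma-1)}\big).
\end{equation}
Finally, let
\begin{equation}\label{defc}
c(x,y)=\sum_{j\geq1}c_j(x,y),\qquad c_j(x,y)=\lambda_j^{-1}V_j(x)\chi_j(y),\qquad
F_j=v_j(t,x)\,g_j(y).
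\end{equation}
Then $c\geq0$, $c$ is smooth for $y_1>0$, $||F_j||=1$, and the supports of the $F_j$ lie in
$y_1>0$ and shrink to the origin.

\begin{lem}\label{lc}
The $w_j$ can be chosen so that $w_j\to0$, $\lambda_j\geq w_j^{-2}$, and the following hold.
\begin{enumerate}
\item[(a)] The function $c$ has the regularity stated in Theorem~\ref{t}. In case {\em (ii)}, the
$C^k$-norm of $c_j$ is at most $2^{-j}$.
\item[(b)] For $|\alpha|\leq j$,
\[
|\partial^\alpha F_j|\leq w_j^{-3\ep_j-|\alpha|},\quad
|\partial^\alpha(V_jF_j)|\leq w_j^{-1-3\ep_j-|\alpha|},\quad
|\partial_{y_1}(V_jF_j)|\leq w_j^{-1-3\ep_j}.
\]
\item[(c)] For each excess $\omega$ named in the corresponding case of Theorem~\ref{t},
\[
\lim_{j\to\infty}\,\omega(2\lambda_j)\,w_j^{1/2-3\ep_j}\,=\,0.
\]
\end{enumerate}
\end{lem}

\pf
For each fixed $j$, we impose finitely many conditions, all satisfied when $w_j$ is small
enough. Constants $C_j$ may depend on $j$, but not on $w_j$. The first conditions are
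$w_j\leq2^{-j}$ and $\lambda_j\geq w_j^{-2}$. By \eqref{dV} and \eqref{v}, the inequalities
in (b) hold with $C_jw_j^{-2\ep_j}$ in place of $w_j^{-3\ep_j}$. Hence they hold as stated for
small $w_j$.

In case (i), \eqref{dV} shows that the $C^j$-norm of $c_j$ is at most
$C_j\lambda_j^{-1}w_j^{-1-j}=C_jw_j$, which we make at most $2^{-j}$. The series
\eqref{defc} and all its derivatives then converge uniformly. Since $\omega$ is subpolynomial, and
$\lambda_j$ is a fixed power of $w_j$, we may also require
$\omega(2\lambda_j)\leq w_j^{-1/4}$. This gives (c).

In case (ii), the $C^k$-norm of $c_j$ is at most
$C_j\lambda_j^{-1}w_j^{-1-k}=C_jw_j^{\ep_j}$, which we make at most $2^{-j}$. The expression in (c)
is $2^\mu$ times a power of $w_j$ whose exponent tends to $1/2-\mu(k+1)>0$.

In case (iii), we have $|\partial_{y_1}^{l'}\chi_j|\leq C_j\,(l'!)^{\sigma}$ for all $l'$, because
$\sigma'<\sigma$. Let $X=w_j^{-1/(\sigma-1)}$. From $X^l\leq l!\,e^X$, we get
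$w_j^{-l}\leq(l!)^{\sigma-1}e^{(\sigma-1)X}$. Then \eqref{dV} gives, for all $l$ and $l'$,
\[
|\partial_x^l\partial_{y_1}^{l'}c_j|\,\leq\,C_j\,w_j^{-1}e^{-X}(l!\,l'!)^\sigma
\,\leq\,2^{-j}(l!\,l'!)^\sigma,
\]
if $w_j$ is small. Hence $c\in G^\sigma$. Moreover,
$(1+\log2\lambda_j)^\mu\leq(2+\sigma)^\mu w_j^{-\mu/(\sigma-1)}$, and (c) follows from
$\mu/(\sigma-1)<1/2$.
\cqd

\section{The Loss of Derivatives}\label{s4}

Let $P$ be given by \eqref{P}, with $c$ as in \eqref{defc} and $R$ arbitrary. We have
\begin{equation}\label{adj}
iP^*\,=\,\partial_t-aD_x-\Lambda\,a_+c+iR^*.
\end{equation}
In this section, constants may depend on $R$, on the weight and on the Sobolev indices, but never on $j$.

We first remove the leading effect of $R$. Let $e$ be the unit vector in the direction of $\eta_1$.
Let $b(t,x,y,\zeta)$ be the full symbol of $R^*$, and $b_0(t,x,y)$ the value of its principal symbol at
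$\zeta=e$.

\begin{lem}\label{lh}
There exists $h\in C^\infty(\rn)$, bounded together with all its derivatives, such that
$\partial_th-aD_xh=-ib_0$ on $[-1,1]^n$.
\end{lem}

\pf
Let $f\in C_c^\infty(\rn)$ be equal to $-ib_0$ on $[-1,1]^n$, and let a tilde denote the Fourier
transform in $x$. With $A(t)=\int_0^ta$, define
\[
\tilde h(t,\xi,y)\,=\,\int_{\pm\infty}^t e^{\xi(A(t)-A(t'))}\,\tilde f(t',\xi,y)\,dt',
\qquad\pm\xi>0.
\]
Since $A$ is increasing, the exponential is at most $1$. Also
$\partial_t\tilde h=a\xi\tilde h+\tilde f$. It follows that $\tilde h$ and all its derivatives in $(t,y)$ decrease rapidly
in $\xi$, uniformly in $(t,y)$. The inverse Fourier transform $h$ has the required properties.
\cqd

Our test functions are
\begin{equation}\label{psi}
\psi_j\,=\,e^{i\lambda_jy_1}\,e^{h}F_j.
\end{equation}
On the support of $F_j$ we have $c=\lambda_j^{-1}V_j$. In particular, $a_+c\,\psi_j\in C_c^\infty(\rn)$, and
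$P^*\psi_j$ is a Schwartz function in all three cases.

\begin{lem}\label{lpsi}
Given $s\in\re$ and a weight $\omega$, there is a constant $C$ such that, for all large $j$,
\begin{equation}\label{main}
||\omega(\Lambda)P^*\psi_j||_{-s}\,\leq\,C\,\omega(2\lambda_j)\,w_j^{1/2-3\ep_j}\,||\psi_j||_{-s}.
\end{equation}
\end{lem}

\pf
We omit the index $j$. Let $G=a_+e^hVF$, so that $a_+c\,\psi=\lambda^{-1}e^{i\lambda y_1}G$. By \eqref{adj}
and Lemma~\ref{lh}, we have $e^{-i\lambda y_1}\,iP^*\psi=E_1-E_2+iE_3$, where
\[
E_1=e^h\,(L_Vv)\,g,\qquad E_2=\lambda^{-1}\big(\la\lambda e+D\ra-\lambda\big)G,
\]
\[
E_3=\big(b(t,x,y,\lambda e+D)-b_0\big)(e^hF).
\]

By \eqref{v}, $||E_1||\leq Cw^{1/2-3\ep}$. For $E_2$, the triangle inequality gives
\[
\lambda-|\eta_1|\,\leq\,\la\lambda e+\zeta\ra\,\leq\,|\eta_1|+(\lambda^2+\la\zeta\ra^2)^{1/2}
\,\leq\,\lambda+|\eta_1|+\frac{\la\zeta\ra^2}{2\lambda}.
\]
Using Lemma~\ref{lc}(b) and $\lambda\geq w^{-2}$, we get, for each fixed integer $N\geq0$ and large $j$,
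\[
||E_2||_N\,\leq\,\lambda^{-1}||D_{y_1}G||_N+\lambda^{-2}||G||_{N+2}\,\leq\,Cw^{-N-3\ep}.
\]
For $N=0$, the third inequality in Lemma~\ref{lc}(b) improves this to $||E_2||\leq Cw^{1-3\ep}$.

For $E_3$, we claim that $b(t,x,y,\lambda e+\zeta)-b_0$ and all its derivatives are
$O(\lambda^{-1}\la\zeta\ra)$. Suppose first that no derivative in $\zeta$ is taken. For $|\zeta|\geq\lambda/2$ the claim is
obvious. For $|\zeta|\leq\lambda/2$ it follows from the mean value theorem, since $b$ differs from its
principal symbol by a symbol of order $-1$. If some derivative in $\zeta$ is taken, the claim follows from
$\la\lambda e+\zeta\ra^{-1}\leq C\lambda^{-1}\la\zeta\ra$. Symbols that are $O(\la\zeta\ra)$ together with all their
derivatives define bounded operators from $H^{N+1}$ to $H^N$, with norm controlled by finitely many of these
bounds; this is the Calder\'on-Vaillancourt Theorem \cite{CV}, on the Sobolev scale. Hence
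\[
||E_3||_N\,\leq\,C\lambda^{-1}||e^hF||_{N+1}\,\leq\,Cw^{1-N-3\ep}.
\]

Lemma~\ref{lc}(b) also gives $||E_1||_N\leq Cw^{-N-1-3\ep}$. Since $h$ is bounded and
$w^{-1}\leq\lambda^{1/2}$, we have obtained
\begin{equation}\label{ltwo}
||P^*\psi||\leq Cw^{1/2-3\ep},\qquad||\psi||\geq1/C,
\end{equation}
and
\begin{equation}\label{hn}
||e^{-i\lambda y_1}\psi||_N+||e^{-i\lambda y_1}P^*\psi||_N\,\leq\,Cw^{-N-2}\,\leq\,C\lambda^{1+N/2}.
\end{equation}

It remains to insert the weights. Let $B=\{\zeta;\ |\zeta-\lambda e|\leq\lambda/2\}$. Outside $B$ we have
$\la\zeta\ra\leq5|\zeta-\lambda e|$, and so, for $N\geq|s|+1$,
\[
\omega(\la\zeta\ra)\la\zeta\ra^{|s|}\,\leq\,C\lambda^{|s|+1-N}|\zeta-\lambda e|^N.
\]
Take $N\geq4|s|+6$. By \eqref{hn}, the frequencies outside $B$ contribute at most $C\lambda^{-|s|-1}$, both to
$||\omega(\Lambda)P^*\psi||_{-s}$ and to $||\psi||$. On $B$ we have
$\lambda/2\leq\la\zeta\ra\leq2\lambda$. It now follows from \eqref{ltwo} that, for large $j$,
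\[
||\psi||_{-s}\geq\lambda^{-s}/C\quad\mbox{and}\quad
||\omega(\Lambda)P^*\psi||_{-s}\leq C\lambda^{-s}\big(\omega(2\lambda)w^{1/2-3\ep}+\lambda^{-1}\big).
\]
Since $\lambda^{-1}\leq w^2$, this proves \eqref{main}.
\cqd

We can now prove Theorem~\ref{t}. Fix $s$, and let $\omega$ be an excess named in the case under consideration. By
Lemmas~\ref{lc}(c) and~\ref{lpsi}, there are scalar multiples $\phi_j$ of the $\psi_j$ such that
\[
||\omega(\Lambda)P^*\phi_j||_{-s}\leq1\qquad\mbox{and}\qquad||\phi_j||_{-s}\longrightarrow\infty.
\]
The uniform boundedness principle gives an $f\in H^s$ for which the sequence of $L^2$-pairings $(f,\phi_j)$
is unbounded. Multiplying $f$ by a cutoff equal to $1$ near $[-1,1]^n$, we may take it compactly supported.
Suppose that $u=\omega(\Lambda)u_0$, with $u_0\in H^s$, satisfies $Pu=f$ in $\Omega\cap\{y_1>0\}$, for some
neighborhood $\Omega$ of the origin. For large $j$, that set contains the support of $\phi_j$. Then
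\[
|(f,\phi_j)|\,=\,|(u,P^*\phi_j)|\,=\,|(u_0,\omega(\Lambda)P^*\phi_j)|\,\leq\,||u_0||_s,
\]
a contradiction. The regularity of $c$ was established in Lemma~\ref{lc}(a), and Theorem~\ref{t} is proven.

\medskip

The energy estimates of \cite{D,L06} have constants that depend on finitely many seminorms of the symbol. Our
construction bounds from below the number of derivatives that any such estimate must use, even for
smooth symbols. Indeed, take $R=0$ and $s=0$ in case (ii). The function $P^*\psi_j$ does not change if $c$ is replaced by the single
term $c_j$, which is smooth and has $C^k$-norm at most $2^{-j}$. Lemmas~\ref{lc}(c) and~\ref{lpsi} then yield:

\begin{thm}
Let $k\geq1$ be an integer, $\mu\geq0$, and $\Omega$ a neighborhood of the origin in $\rn$, $n\geq3$. Suppose that
the estimate
\[
||\psi||\,\leq\,C\,||P^*\psi||_\mu,\qquad\psi\in C_c^\infty(\Omega),
\]
holds with one constant $C$ for all the operators \eqref{P} with $R=0$ and with $c\geq0$ smooth, having bounded
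derivatives and $C^k$-norm at most $1$. Then $\mu\geq1/(2k+2)$.
\end{thm}

\begin{thebibliography}{99}

\bibitem{BF} {\sc R. Beals \&\ C. Fefferman}, {\em On local solvability of linear partial
differential equations}, Ann. of Math. (2) {\bf 97} (1973), 482-498.

\bibitem{BS} {\sc A. B\"ottcher \&\ B. Silbermann}, Analysis of Toeplitz Operators, second edition,
Springer, Berlin, 2006.

\bibitem{CV} {\sc A. P. Calder\'on \&\ R. Vaillancourt}, {\em On the boundedness of
pseudo-differential operators}, J. Math. Soc. Japan {\bf 23} (1971), 374-378.

\bibitem{D} {\sc N. Dencker}, {\em The resolution of the Nirenberg-Treves conjecture},
Ann. of Math. (2) {\bf 163} (2006), 405-444.

\bibitem{H4} {\sc L. H\"ormander}, The Analysis of Linear Partial Differential Operators IV,
Springer, Berlin, 1985.

\bibitem{H96} {\sc L. H\"ormander}, {\em On the solvability of pseudodifferential equations}, in
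Structure of Solutions of Differential Equations (Katata/Kyoto, 1995), World Scientific, 1996, 183-213.

\bibitem{L88} {\sc N. Lerner}, {\em Sufficiency of condition $(\psi)$ for local solvability in two
dimensions}, Ann. of Math. (2) {\bf 128} (1988), 243-258.

\bibitem{L94} {\sc N. Lerner}, {\em Nonsolvability in $L^2$ for a first order operator satisfying
condition $(\psi)$}, Ann. of Math. (2) {\bf 139} (1994), 363-393.

\bibitem{L06} {\sc N. Lerner}, {\em Cutting the loss of derivatives for solvability under condition
$(\Psi)$}, Bull. Soc. Math. France {\bf 134} (2006), 559-631.

\bibitem{Lb} {\sc N. Lerner}, Metrics on the Phase Space and Non-Selfadjoint Pseudo-Differential
Operators, Birkh\"auser, Basel, 2010.

\bibitem{NT} {\sc L. Nirenberg \&\ F. Treves}, {\em On local solvability of linear partial differential
equations, I and II}, Comm. Pure Appl. Math. {\bf 23} (1970), 1-38 and 459-509.

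\end{thebibliography}
\end{document}
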